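\documentclass{amsart}

\usepackage{amssymb,amsfonts,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}

\title{On primitive automorphisms of blow-ups of $\PP^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{automorphism, rational manifold, topological entropy, primitivity, cubic fourfold}
\subjclass[2020]{14J50, 32H50, 14E07, 14J35}

\begin{document}

\begin{abstract}
We construct rational fourfolds, obtained from $\PP^4$ by eleven blow-ups along smooth surfaces, which carry primitive automorphisms of positive topological entropy. By a theorem of Lesieutre, no smooth blow-up of $\PP^3$ has this property. Our fourfolds depend on nine moduli, and their automorphism group is the $2$-congruence subgroup of the Weyl group of type $E_{10}$.
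\end{abstract}

\maketitle

\section{Introduction}

Rational surface automorphisms of positive entropy are found by blowing up ten or more carefully chosen points of $\PP^2$; see \cite{Nag,BK,McM}. The oldest examples are Coble's \cite{Cob}. He showed that the blow-up of the ten nodes of a general rational plane sextic has automorphism group $W_{10}(2)$, the $2$-congruence subgroup of the Weyl group of type $E_{10}$ (see also \cite{CD}). It is natural to ask whether blowing up smooth subvarieties of $\PP^k$, $k\geq3$, can produce interesting dynamics as well \cite{Bay,Bed}. The automorphisms one is after are those which do not split into lower dimensional systems. Following Zhang \cite{Zha}, an automorphism $f$ of $X$ is called \textit{primitive} if there is no dominant rational map $\pi:X\dashrightarrow B$ with $0<\dim B<\dim X$ and $\pi\circ f=g\circ\pi$ for some birational self-map $g$ of $B$.

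The published results on this question point to a negative answer. If the centers have dimension at most $r$ and $k>2r+2$, then all automorphisms have zero entropy \cite{Bay,BC}; see also \cite{Tru}. The same holds for $k=4$ and $r=1$ \cite{LL}. For $k=3$ and arbitrary smooth centers, Lesieutre \cite{Les} proved that every automorphism of positive entropy has an imprimitive iterate. We show that in dimension four the answer is positive, and that Coble's theorem has an exact counterpart there.

\begin{thm}\label{main}
Let $\Sigma\subset\PP^4$ be a smooth complete intersection of a quadric and a cubic which contains ten pairwise disjoint smooth conics. Assume that $\NS(\Sigma)$ is generated by the hyperplane class and these conics. Let $X$ be obtained from $\PP^4$ by blowing up $\Sigma$ and then, one after the other, the proper transforms of the ten planes spanned by the conics. Then all eleven centers are smooth surfaces, and
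$$\Aut(X)\cong W_{10}(2).$$
Such surfaces $\Sigma$ exist, and the resulting fourfolds depend on nine moduli.
\end{thm}

In particular, $\Aut(X)$ is a lattice in $O(1,9)$. Our second result describes the dynamics of its elements.

\begin{thm}\label{primitive}
Let $X$ be as in Theorem \ref{main}. Then $X$ has automorphisms of positive entropy, and each of them is primitive, as are all its nontrivial iterates. If $f\in\Aut(X)$ corresponds to an element of $W_{10}(2)$ of spectral radius $\lambda$, then
$$\lambda_1(f)=\lambda_3(f)=\lambda,\qquad\lambda_2(f)=\lambda^2,\qquad h_{top}(f)=2\log\lambda.$$
\end{thm}

To our knowledge, these are the first primitive automorphisms of positive entropy on a smooth blow-up of $\PP^k$ with $k\geq 3$. Primitive automorphisms of other rational manifolds were obtained by Oguiso and Truong \cite{OT} from a torus quotient, and by Oguiso \cite{Ogu} in every even dimension from Hilbert schemes of points on surfaces. Blowing up points of $\PP^k$ is known to give pseudo-automorphisms with dynamical degree larger than one; see for instance \cite{PZ}.

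The proof views $X$ as the blow-up of a nodal cubic fourfold at its node and along ten planes which meet pairwise in points. Any three of the planes define a quadratic transformation to another such cubic. This gives an action of $W_{10}$ on these configurations, and the Torelli theorem shows that $W_{10}(2)$ acts trivially. The plan is modeled on Coble's, and the use of Torelli follows the case of Enriques surfaces \cite{BP}. Cubic fourfolds with ten pairwise incident planes were studied by Dolgachev and Markushevich \cite{DM}, and a related quadratic transformation of cubic fourfolds by Fan and Lai \cite{FL}. The closest earlier work is by Secci \cite{Sec}, who proves that the blow-up of a smooth cubic along eight suitably general such planes is Fano. The contraction to a second cubic determined by three planes appears there for smooth cubics. We prove the version we need in Proposition \ref{cremona}.

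\section{Preliminaries}

We work over $\CC$. For a nondegenerate lattice $N$, let $\Delta(N)=N^\vee/N$ be its discriminant group. If $N$ is a primitive sublattice of a unimodular lattice $\Lambda$ and $T=N^\perp$, there is a canonical isomorphism $\Delta(N)\cong\Delta(T)$. A pair of isometries of $N$ and $T$ extends to $\Lambda$ if and only if the two induce the same automorphism of this group.

Let $\ZZ^{1,10}$ have orthogonal basis $e_0,\dots,e_{10}$ with $\la e_0,e_0\ra=1$ and $\la e_i,e_i\ra=-1$ for $i\geq1$. Put $\kappa=-3e_0+e_1+\dots+e_{10}$. Since $\la\kappa,\kappa\ra=-1$, we have $\ZZ^{1,10}=\kappa^\perp\oplus\ZZ\kappa$, and $\kappa^\perp$ is the even unimodular lattice of signature $(1,9)$. The Weyl group $W_{10}$ is generated by the permutations of $e_1,\dots,e_{10}$ and the reflection in $e_0-e_1-e_2-e_3$. It is the group of all isometries which fix $\kappa$ and preserve each half of the positive cone \cite[Chapter II]{CoD}. The subgroup of elements congruent to the identity modulo $2$ is denoted by $W_{10}(2)$.

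\subsection{Blow-ups of fourfolds}\label{blowups}
Let $\sigma:\widetilde M\to M$ be the blow-up of a smooth projective fourfold along a smooth surface $S$. Write $j:E\to\widetilde M$ for the exceptional divisor, $p:E\to S$ for its projection, and $\eps=j_*p^*$. There is an orthogonal decomposition, compatible with Hodge structures,
\begin{equation}\label{decomp}
H^4(\widetilde M,\ZZ)=\sigma^*H^4(M,\ZZ)\oplus\eps\big(H^2(S,\ZZ)\big),\qquad\eps(a)\cdot\eps(b)=-a\cdot b,
\end{equation}
and we have
\begin{equation}\label{key}
E^2=-\sigma^*[S]+\eps\big(c_1(N_{S/M})\big);
\end{equation}
see \cite[Theorem 7.31]{Voi} and \cite[Proposition 6.7]{Ful}. Let $N(M)\subset H^4(M,\ZZ)$ be the lattice of integral $(2,2)$ classes and $T(M)$ its orthogonal complement. Suppose $M$ is obtained from $\PP^4$ by blowing up a K3 surface $\Sigma$ and then some smooth rational surfaces. By \eqref{decomp}, $\eps$ identifies the transcendental lattice $T(\Sigma)$ with $T(M)$, up to the sign of the form and a Tate twist.

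Suppose that smooth surfaces $S_1,\dots,S_m\subset M$ meet pairwise transversally and no three have a common point. Then the blow-up of their reduced union equals the successive blow-up of their proper transforms, in any order. Each center is $S_i$ blown up at its intersection points with the preceding surfaces, and the total transform of $S_i$ is an irreducible divisor. All this is clear from the local model $\mathrm{Bl}_0\CC^2\times\mathrm{Bl}_0\CC^2$.

\subsection{K3 surfaces}
We use the following standard facts; see \cite{Huy}, and \cite{SD} for (K2).
\begin{itemize}
\item[(K1)] Let $L$ be a primitive sublattice of signature $(1,\rho-1)$ in the K3 lattice $U^3\oplus E_8(-1)^2$. A very general point of the period domain of $L^\perp$, which has dimension $20-\rho$, is the period of a K3 surface with N\'eron--Severi lattice $L$. If $H\in L$ has positive square and is orthogonal to no vector of square $-2$ in $L$, the marking can be chosen so that $H$ is ample.
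\item[(K2)] Let $H$ be ample with $H^2=6$, and suppose that no divisor class $e$ has $e^2=0$ and $H\cdot e\in\{1,2\}$. Then $|H|$ embeds the surface in $\PP^4$ as the complete intersection of a quadric and a cubic.
\item[(K3)] A Hodge isometry between the second integral cohomology groups of two K3 surfaces which maps an ample class to an ample class is induced by a unique isomorphism.
\item[(K4)] If $\Sigma$ is projective and $T(\Sigma)$ has odd rank, its only Hodge isometries are $\pm1$.
\end{itemize}

\subsection{Dynamical degrees}
For an automorphism $f$ of a projective manifold $X$ of dimension $k$, the dynamical degree $\lambda_i(f)$ is the spectral radius of $f^*$ on $H^{i,i}(X,\RR)$. Poincar\'e duality gives $\lambda_i(f)=\lambda_{k-i}(f^{-1})$. By the theorem of Gromov and Yomdin, $h_{top}(f)=\max_i\log\lambda_i(f)$; see \cite[Section 2]{Ogu}.

\section{Proofs of Theorem 1.1 and Theorem 1.2}

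\subsection{Ten conics and ten planes}
We call $(\Sigma;C_1,\dots,C_{10})$ \textit{admissible} if $\Sigma$ and the ordered conics $C_i$ satisfy the hypotheses of Theorem \ref{main}. Then $\Sigma$ is a K3 surface, and $\NS(\Sigma)$ is the lattice $L$ with basis $H,C_1,\dots,C_{10}$ and
$$H^2=6,\qquad H\cdot C_i=2,\qquad C_i^2=-2,\qquad C_i\cdot C_j=0\quad(i\neq j).$$
The class $D=H+\sum C_i$ has square $26$ and is orthogonal to every $C_i$. Hence
\begin{equation}\label{disc}
L\cong\la26\ra\oplus\la-2\ra^{10},\qquad\Delta(L)\cong(\ZZ/2)^{11}\oplus\ZZ/13.
\end{equation}
In particular, all intersection numbers in $L$ are even.

\begin{lem}\label{exist}
Admissible configurations exist, and their periods include the very general points of a domain of dimension nine.
\end{lem}

\begin{proof}
Four pairwise orthogonal simple roots span a primitive copy of $\la-2\ra^4$ in $E_8(-1)$, and $U$ contains primitive vectors of every even square. So $L$ embeds primitively in the K3 lattice. For $x\in L$ we have $x^2\equiv H\cdot x\pmod4$, because both sides are additive modulo $4$ and they agree on the basis. Thus no vector of square $-2$ is orthogonal to $H$, and $H\cdot e$ is divisible by $4$ whenever $e^2=0$. By (K1) and (K2) we obtain smooth sextic surfaces $\Sigma\subset\PP^4$ with $\NS(\Sigma)=L$ and hyperplane class $H$. The class $C_i$ is effective by Riemann--Roch. It has degree two and $\Sigma$ contains no line, so it is the class of a smooth conic. These conics are disjoint because $C_i\cdot C_j=0$.
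\end{proof}

Let $\Sigma=\{F_2=F_3=0\}\subset\PP^4$ be any smooth complete intersection of a quadric $Q_0=\{F_2=0\}$ and a cubic. Put
$$Y=\{x_0F_2+F_3=0\}\subset\PP^5,\qquad o=[1:0:\dots:0].$$
We recall the classical relation between $\Sigma$ and $Y$ (see \cite[Section 4.2]{Has}). If $Q_0$ is smooth, then $o$ is an ordinary double point and is the only singular point of $Y$. Conversely, every cubic fourfold whose only singularity is an ordinary double point comes from a smooth $\Sigma$ in this way. Projection from $o$ is an isomorphism $Y\setminus\{F_2=0\}\to\PP^4\setminus Q_0$, and it extends to an isomorphism
$$\mathrm{Bl}_oY\cong\mathrm{Bl}_\Sigma\PP^4=:X_1.$$
The exceptional divisor $Q$ over $o$ is the proper transform of $Q_0$.

\begin{lem}\label{even}
Assume that all intersection numbers in $\NS(\Sigma)$ are even. Then $Q_0$ is smooth, no plane of $Y$ contains $o$, and the planes of $Y$ correspond bijectively to the smooth conics of $\Sigma$: a plane projects onto the span of its conic. For distinct conics $C,C'$ with corresponding planes $P,P'\subset Y$, one of the following holds:
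\begin{itemize}
\item[(a)] $C\cdot C'=2$ and $P\cap P'$ is a line;
\item[(b)] $C\cap C'=\emptyset$, $P\cap P'$ is a point, and $P,P'$ span a hyperplane which does not contain $o$.
\end{itemize}
\end{lem}

\begin{proof}
There are no curves of odd degree on $\Sigma$. A singular quadric in $\PP^4$ contains a plane, which would cut a curve of degree three on $\Sigma$. So $Q_0$ is smooth and contains no plane. A plane of $Y$ through $o$ would project to a line of $\Sigma$.

Any other plane $P\subset Y$ is the graph $x_0=l$ of a linear form over a plane $\bar P\subset\PP^4$, and $F_3=-lF_2$ on $\bar P$. Hence the conic $\bar P\cap Q_0$ lies on $\Sigma$. It is smooth, since $\Sigma$ contains no line. Conversely, if a conic $C\subset\Sigma$ spans $\bar P$, then $\bar P\cap Q_0=C$. So $F_3=-lF_2$ on $\bar P$ for a unique linear form $l$, which determines $P$.

For distinct conics, $C\cap C'=\bar P\cap\bar P'\cap Q_0$ as schemes, and $C\cdot C'$ is the length of this scheme. If $\bar P\cap\bar P'$ is a line, that line is not contained in $Q_0$, and we get (a). If $\bar P\cap\bar P'$ is a point, the length is at most one, hence zero by parity. The point then lies outside $Q_0$, so $P\cap P'$ is a single point. The hyperplane spanned by $P$ and $P'$ projects onto $\PP^4$, so it does not contain $o$.
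\end{proof}

From now on $(\Sigma;C_i)$ is admissible, and $P_i\subset Y$ is the plane corresponding to $C_i$. By Lemma \ref{even}, any two of these planes meet in one point.

\begin{lem}\label{planes}
The only planes in $Y$ are $P_1,\dots,P_{10}$, and any three of them span $\PP^5$.
\end{lem}

\begin{proof}
Suppose $C=aD-\sum m_iC_i$ is a further conic on $\Sigma$. By Lemma \ref{even}, $C\cdot C_i=2m_i\in\{0,2\}$, so $0\leq\sum m_i\leq10$. But $H\cdot C=2$ gives $\sum m_i=13a-1$, which is impossible. This proves the first claim. In particular, no two planes of $Y$ meet along a line.

Suppose that $P_3$ lies in the hyperplane spanned by $P_1$ and $P_2$. On this hyperplane choose coordinates $(x,y,z)\in\CC^2\times\CC^2\times\CC$ with $P_1=\{x=0\}$ and $P_2=\{y=0\}$. The equation $F$ of $Y$ restricts to an element of the ideal $(x_1,x_2)(y_1,y_2)$. So for $s,t\in\CC^2$ we can write
$$F(\mu s,\nu t,z)=\mu\nu\,\big(A_1(s,t)\mu+A_2(s,t)\nu+A_3(s,t)z\big),$$
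where $A_1,A_2,A_3$ have bidegrees $(2,1)$, $(1,2)$, $(1,1)$. A common zero $(s,t)\in\PP^1\times\PP^1$ of the $A_i$ would give a plane $\{(\mu s,\nu t,z)\}\subset Y$ meeting $P_1$ along a line. We reach a contradiction by finding such a zero.

If $P_3$ contains the point $P_1\cap P_2$, it is the cone over a line of $\PP^3$ skew to $\{x=0\}$ and $\{y=0\}$. We may then assume $P_3=\{x=y\}$. This gives $A_3(s,s)=0$ and $A_1(s,s)+A_2(s,s)=0$ for all $s$. Any root of the binary cubic $A_1(s,s)$ is a common zero.

Otherwise $P_3$ has equations $z=l(x,y)$ and $l_1(x)=l_2(y)$. Here $l_1,l_2\neq0$, because $P_3$ meets $P_1$ and $P_2$ only in points. We may assume $P_3=\{z=0,\ x_1=y_1\}$. Substituting $(\mu,\nu,z)=(t_1,s_1,0)$ gives $t_1A_1+s_1A_2=0$. So $A_1=s_1G$ and $A_2=-t_1G$ with $G$ of bidegree $(1,1)$. The two forms $G$ and $A_3$ of bidegree $(1,1)$ have a common zero.
\end{proof}

Three planes through one point would lie in the tangent hyperplane of $Y$ at that point. So the $P_i$ lie in the smooth locus of $Y$, meet pairwise transversally, and no three have a common point. By Section \ref{blowups}, the eleven centers in Theorem \ref{main} are smooth, and $X$ is the blow-up of $Y$ at $o$ and along $P_1\cup\dots\cup P_{10}$. In particular, $X$ does not depend on the order of the conics.

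Let $h$ be the pull-back of the hyperplane class of $Y$, and let $E_i$ be the total transform of $P_i$. We suppress pull-backs from the notation. If $h_0$ is the hyperplane class of $\PP^4$ and $E_0$ is the exceptional divisor over $\Sigma$, then
\begin{equation}\label{basis}
h_0=h-Q,\qquad E_0=2h_0-Q=2h-3Q.
\end{equation}
Therefore $\Pic(X)=V\oplus\ZZ Q$, where $V$ has basis $h,E_1,\dots,E_{10}$. We identify $V$ with $\ZZ^{1,10}$ by this basis. Then $K_X=-5h_0+E_0+\sum_{i\geq1}E_i=\kappa+2Q$.

\subsection{The quadratic transformation}
In this subsection $\{i,j,l\}=\{1,2,3\}$, and $a,b\geq4$.

\begin{prop}\label{cremona}
There are an admissible configuration $(\Sigma';C'_1,\dots,C'_{10})$, with fourfold $X'$, and an isomorphism $g:X\to X'$ such that
$$g^*h'=2h-E_1-E_2-E_3,\quad g^*E'_i=h-E_j-E_l,\quad g^*E'_a=E_a,\quad g^*Q'=Q.$$
\end{prop}

\begin{proof}
\textit{Step 1: the new cubic.} Choose vectors representing the three points $P_j\cap P_l$, and one further vector in each $P_i$, off the line joining the two points it contains. By Lemma \ref{planes} these six vectors form a basis. In the corresponding coordinates $(u_1,u_2,u_3;v_1,v_2,v_3)$ we have
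$$P_i=\{u_j=u_l=v_i=0\},$$
and $P_j,P_l$ span the hyperplane $\{u_i=0\}$. The equation $F$ of $Y$ is a combination of cubic monomials $\prod u_i^{m_i}v_i^{n_i}$ satisfying
\begin{equation}\label{monomial}
m_j+m_l+n_i\geq1\qquad\text{for }i=1,2,3.
\end{equation}
Let $c_i$ be the coefficient of $u_iv_i^2$ in $F$, and $c_0$ that of $v_1v_2v_3$. The only monomial in \eqref{monomial} divisible by $v_i^2$ is $u_iv_i^2$, so smoothness of $Y$ at $P_j\cap P_l$ gives $c_i\neq0$. On the plane $\{u_1=u_2=u_3=0\}$ we have $F=c_0v_1v_2v_3$. This plane meets $P_1$ along a line, so it is not contained in $Y$, and $c_0\neq0$.

Consider the map
$$\varphi(u;v)=(u_2u_3,\,u_1u_3,\,u_1u_2;\ u_1v_1,\,u_2v_2,\,u_3v_3).$$
It satisfies $\varphi\circ\varphi=u_1u_2u_3\cdot\mathrm{id}$, and it is a biregular involution of the open set $\Omega=\{u_1u_2u_3\neq0\}\subset\PP^5$. The pull-back of the monomial above is $\prod u_i^{m_j+m_l+n_i}v_i^{n_i}$. Hence there is a cubic form $F'$ with
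\begin{equation}\label{FF}
F\circ\varphi=u_1u_2u_3F',\qquad F'\circ\varphi=u_1u_2u_3F.
\end{equation}
The second identity shows that the monomials of $F'$ also satisfy \eqref{monomial}. The coefficients of $u_iv_i^2$ and $v_1v_2v_3$ in $F'$ are again $c_i$ and $c_0$. In particular no $u_i$ divides $F'$. So $Y'=\{F'=0\}$ is an integral cubic, birational to $Y$ through $\varphi$, and it contains the three planes $P'_i=\{u_j=u_l=v_i=0\}$.

\textit{Step 2: the graph.} Let $J$ be the ideal generated by the six components of $\varphi$. By \eqref{monomial}, the ideal of $P_1\cup P_2\cup P_3$ is $J+(v_1v_2v_3)$. Since $F\equiv c_0v_1v_2v_3$ modulo $J$, this ideal equals $J+(F)$. Thus the blow-up $Z$ of $Y$ along $P_1\cup P_2\cup P_3$ is the closure of the graph of $\varphi:Y\dashrightarrow Y'$. The same argument applies to $F'$. As $\varphi$ is an involution, $Z$ is also the blow-up of $Y'$ along $P'_1\cup P'_2\cup P'_3$.

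\textit{Step 3: the singularities of $Y'$.} We show that $Y'$ is smooth along $P'_1$; the other two planes are treated in the same way. At a point $(0,0,0;0,v_2,v_3)$ we have $\partial F'/\partial v_1=c_0v_2v_3$. This vanishes only at two coordinate points, where $Y'$ is smooth because $c_2,c_3\neq0$.

The remaining points of $P'_1$ have the form $p=(1,0,0;0,s,t)$. We have
$$\varphi(u_1,u_2,u_3;v_1,su_3,tu_2)=u_2u_3\,p+u_1\,(0,u_3,u_2;v_1,0,0).$$
Comparing the terms linear in $u_1$ in the second identity of \eqref{FF}, we get
$$F(0,u_2,u_3;v_1,su_3,tu_2)=u_2u_3\Big(u_3\frac{\partial F'}{\partial u_2}(p)+u_2\frac{\partial F'}{\partial u_3}(p)+v_1\frac{\partial F'}{\partial v_1}(p)\Big).$$
If $p$ were singular, $Y$ would contain the plane $\{u_1=0,\ v_2=su_3,\ v_3=tu_2\}$. This plane meets $P_2$ along a line, contrary to Lemma \ref{planes}.

By Lemma \ref{even}(b), $o\in\Omega$. So $o'=\varphi(o)$ is an ordinary double point of $Y'$. The variety $Z$ has only one singular point, and $Z\to Y'$ is an isomorphism outside the three planes. Hence $o'$ is the only singular point of $Y'$, and $Y'$ comes from a smooth complete intersection $\Sigma'\subset\PP^4$.

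On $Z$ we have $h'=2h-E_1-E_2-E_3$ by Step 2. The projection $[u_j:u_l:v_i]$ from $P'_i$, composed with $\varphi$, is the projection $[u_l:u_j:v_i]$ from $P_i$. Therefore $h'-E'_i=h-E_i$, that is, $E'_i=h-E_j-E_l$.

\textit{Step 4: the other seven planes.} The proper transform $\widetilde P_a\subset Z$ is the blow-up of $P_a$ at three distinct points. The map $\widetilde P_a\to Y'$ is given by a base point free subsystem of the conics through these points, so the points are not collinear. The subsystem has self-intersection $1$, hence it is the complete net. Thus $\widetilde P_a$ maps birationally onto a plane $P'_a\subset Y'$.

By Lemma \ref{planes}, $P_a$ meets $\Omega$. So $P'_a$ meets $\Omega$ as well, and $\widetilde P_a$ is its proper transform. In particular $\widetilde P_a\not\subset E'_i$. The curve $\widetilde P_a\cap E'_i$ has $h'$-degree
$$(2h-E_1-E_2-E_3)\cdot(h-E_j-E_l)\cdot\widetilde P_a=2-1-1=0,$$
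so its image $P'_a\cap P'_i$ is finite. For $a\neq b$ the set $\widetilde P_a\cap\widetilde P_b$ is finite, and $Z\to Y'$ is an isomorphism outside $P_1'\cup P_2'\cup P_3'$. Hence $P'_a\cap P'_b$ is finite too. We have found ten distinct planes in $Y'$, no two of which meet along a line.

\textit{Step 5: admissibility.} Let $X_4$ be the blow-up of $Z$ at its singular point. It is obtained from $\PP^4$ by blowing up $\Sigma$ and three smooth rational surfaces. By Steps 2 and 3, it is also obtained from $\PP^4$ by blowing up $\Sigma'$ and three smooth rational surfaces. So $T(\Sigma')\cong T(\Sigma)$ by Section \ref{blowups}. It follows that $\NS(\Sigma')$ has rank $11$ and discriminant group $(\ZZ/2)^{11}\oplus\ZZ/13$. All eleven elementary divisors of its Gram matrix are therefore even, and so all intersection numbers in $\NS(\Sigma')$ are even.

Lemma \ref{even} now applies to $\Sigma'$. By Step 4, the ten planes correspond to pairwise disjoint smooth conics $C'_1,\dots,C'_{10}$. Together with the hyperplane class they span a copy of $L$ in $\NS(\Sigma')$. The two lattices have the same rank and discriminant, so they are equal. Thus $(\Sigma';C'_1,\dots,C'_{10})$ is admissible.

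Finally, both $X$ and $X'$ are obtained from $X_4$ by blowing up the proper transforms of $\widetilde P_4,\dots,\widetilde P_{10}$. This gives $g$, and the formulas follow from Step 3.
\end{proof}

\subsection{The cohomology of $X$}
Let $\eps:H^2(\Sigma,\ZZ)\to H^4(X,\ZZ)$ be the embedding given by \eqref{decomp}.

\begin{lem}\label{cohom}
\begin{itemize}
\item[(i)] We have $Q^4=-2$ and $Q\cdot V=0$, and for $\alpha,\beta,\gamma,\delta\in V$,
$$\alpha\cdot\beta\cdot\gamma\cdot\delta=\la\alpha,\beta\ra\la\gamma,\delta\ra+\la\alpha,\gamma\ra\la\beta,\delta\ra+\la\alpha,\delta\ra\la\beta,\gamma\ra.$$
\item[(ii)] $\eps(H)=2h^2+3Q^2$ and $\eps(C_i)=h^2+Q^2+E_i^2$.
\item[(iii)] The cup product identifies $N(X)$ with $N:=\Sym^2V\oplus\ZZ Q^2$.
\item[(iv)] For $w\in W_{10}$, let $w_N$ be the isometry $\Sym^2w\oplus\mathrm{id}$ of $N$. It acts trivially on the $13$-part of $\Delta(N)$. It acts trivially on all of $\Delta(N)$ if and only if $w\in W_{10}(2)$.
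\end{itemize}
\end{lem}

\begin{proof}
(i) The divisor $Q$ is a smooth quadric with normal bundle $\mathcal O(-1)$. It is disjoint from the $E_i$ and from a general member of $|h|$. This gives the assertions on $Q$.

The normal bundle of $P_i$ in $Y$ has total Chern class $(1+h)^3/(1+3h)=1+3h^2$. Taking $P_i$ as the first of the ten planes to be blown up, \eqref{key} gives
\begin{equation}\label{Esq}
E_i^2=-[P_i],
\end{equation}
where $[P_i]$ is pulled back from $X_1$. A monomial of degree four in $h,E_1,\dots,E_{10}$ vanishes if some $E_i$ occurs in it exactly once. To see this, take $P_i$ as the last center and use the projection formula. By \eqref{Esq}, the other monomials are
$$h^4=3,\qquad h^2E_i^2=-1,\qquad hE_i^3=0,\qquad E_i^2E_j^2=1\ \ (i\neq j),\qquad E_i^4=3.$$
These values agree with the stated formula.

(ii) By \eqref{basis}, $\eps(H)=h_0E_0=2h^2+3Q^2$. In $X_1$ the plane $P_i$ satisfies $P_i\cdot h_0^2=1$, and it meets $E_0$ transversally along a curve which maps isomorphically onto $C_i$. So $P_i\cdot\eps(x)=C_i\cdot x$ for all $x\in H^2(\Sigma,\ZZ)$, and \eqref{decomp} gives $[P_i]=h_0^2-\eps(C_i)$. Now use \eqref{Esq} and $h_0^2=h^2+Q^2$.

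(iii) The center corresponding to $P_i$ has Picard number $i$. By \eqref{decomp}, $N(X)$ has rank $1+11+55=67$. Since $H^4(X,\ZZ)$ is unimodular, $\Delta(N(X))\cong\Delta(T(\Sigma))\cong\Delta(L)$, a group of order $2^{11}\cdot13$.

Consider the $67$ monomials which form the basis of $N$. By (i), the Gram matrix of $h^2,-E_1^2,\dots,-E_{10}^2$ has $3$ on the diagonal and $1$ elsewhere, so its determinant is $2^{10}\cdot13$. The remaining monomials $hE_i$, $E_iE_j$ $(i<j)$ and $Q^2$ are orthogonal to these and to each other, and have squares $-1$, $1$ and $-2$. So the monomials span a sublattice of $N(X)$ with the same rank and discriminant, and they form a basis of it.

(iv) The class $\xi=h^2-\sum E_i^2$ satisfies $\xi\cdot\alpha\cdot\beta=13\la\alpha,\beta\ra$ and $\xi\cdot Q^2=0$. So $\xi$ is fixed by $w_N$, and $\xi/13$ generates the $13$-part of $\Delta(N)$. By \eqref{disc}, the $2$-part is killed by $2$, hence is contained in $\frac12N/N$. If $w\in W_{10}(2)$, then $w_N$ acts trivially on $\frac12N/N$, and so on $\Delta(N)$.

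Conversely, suppose that $w_N$ acts trivially on $\Delta(N)$. For $\alpha\in\kappa^\perp$ the number $\la\alpha,\alpha\ra$ is even, so $\alpha^2/2\in N^\vee$ by (i). Hence $(w\alpha)^2\equiv\alpha^2\pmod{2N}$. Comparing the coefficients of $h^2$ and of the $E_i^2$ gives $w\alpha\equiv\alpha\pmod 2$. Since $w\kappa=\kappa$ and $V=\kappa^\perp\oplus\ZZ\kappa$, we get $w\in W_{10}(2)$.
\end{proof}

\subsection{The automorphism group}

\begin{proof}[Proof of Theorem \ref{main}]
Existence was proved in Lemma \ref{exist}. The fourfold $X$ determines the Hodge lattice $T(\Sigma)$, hence the period of $\Sigma$ up to a countable group. So the fourfolds depend on nine moduli. It remains to compute $\Aut(X)$.

\textit{Every automorphism acts on $V$ by an element of $W_{10}(2)$.} Let $f\in\Aut(X)$. Then $f^*$ preserves the quartic form
$$(\alpha+tQ)^4=3\la\alpha,\alpha\ra^2-2t^4\qquad(\alpha\in V).$$
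The complex critical points of this form are the isotropic vectors of $V\otimes\CC$. They span $V\otimes\CC$, so $f^*V=V$. The subgroup $\ZZ Q$ consists of the classes $x$ with $x\cdot\alpha^3=0$ for all $\alpha\in V$. As $Q$ is effective, it follows that $f^*Q=Q$.

The map $w=f^*|_V$ preserves $\la\alpha,\alpha\ra^2$. Since $V$ has signature $(1,10)$, it is an isometry. It fixes $\kappa=K_X-2Q$. Since $h$ and $f^*h$ are nef, $3\la h,wh\ra=h^3\cdot f^*h\geq0$, so $w$ preserves each half of the positive cone. Hence $w\in W_{10}$, and $f^*$ acts on $N$ as $w_N$.

On $T(X)$, which has rank $11$, the map $f^*$ is $\pm1$ by (K4). The actions on $\Delta(N)$ and $\Delta(T(X))$ agree, and the first is trivial on the $13$-part. So $f^*$ is the identity on $T(X)$, and $w_N$ is trivial on $\Delta(N)$. By Lemma \ref{cohom}(iv), $w\in W_{10}(2)$.

\textit{The action on $V$ is faithful.} Suppose that $w$ is the identity. Then $f^*$ is the identity on $\Pic(X)$ and on $H^4(X,\ZZ)$. It fixes $h_0$ and $E_0$, so $f$ is induced by a projective transformation of $\PP^4$ preserving $\Sigma$. This transformation acts trivially on $H^2(\Sigma,\ZZ)$, so it is the identity on $\Sigma$ by (K3). As $\Sigma$ is irreducible and spans $\PP^4$, we get $f=\mathrm{id}$.

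\textit{Every element of $W_{10}(2)$ occurs.} For each admissible configuration, Proposition \ref{cremona} realizes the reflection in $e_0-e_1-e_2-e_3$ by an isomorphism onto the fourfold of another admissible configuration. Reordering the conics does the same for the permutations. By composition, for every $w\in W_{10}$ there are an admissible $(\Sigma';C'_i)$ and an isomorphism $g:X\to X'$ with $g^*Q'=Q$ and $g^*|_{V'}=w$. Here $V$ and $V'$ are both identified with $\ZZ^{1,10}$. Accordingly $N(X)$ and $N(X')$ are both identified with $N$, and $g^*$ acts there as $w_N$.

Let $w\in W_{10}(2)$. By Lemma \ref{cohom}(iv), the isometry $w_N^{-1}\oplus\mathrm{id}$ of $N(X)\oplus T(X)$ extends to $H^4(X,\ZZ)$. Composing it with $g^*$, we obtain a Hodge isometry
$$\Psi:H^4(X',\ZZ)\to H^4(X,\ZZ)$$
which is the identity on $N$. By Lemma \ref{cohom}(ii), $\Psi$ maps $\eps'(H')$ to $\eps(H)$ and $\eps'(C'_i)$ to $\eps(C_i)$. The sublattice $\eps(H^2(\Sigma,\ZZ))$ is primitive, and it is spanned over $\mathbb Q$ by $T(X)$, $\eps(H)$ and the $\eps(C_i)$. The same holds for $X'$. Hence $\Psi$ restricts to a Hodge isometry $H^2(\Sigma',\ZZ)\to H^2(\Sigma,\ZZ)$ with $H'\mapsto H$ and $C'_i\mapsto C_i$.

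By (K3), this isometry is induced by an isomorphism $\Sigma\to\Sigma'$. It preserves the hyperplane class, so it is the restriction of a projective transformation, and it maps $C_i$ to $C'_i$. It therefore lifts to an isomorphism $\tau:X\to X'$ with $\tau^*h'=h$, $\tau^*E'_i=E_i$ and $\tau^*Q'=Q$. Then $f=\tau^{-1}\circ g$ is an automorphism of $X$ with $f^*|_V=w$.

Thus $f\mapsto(f^{-1})^*|_V$ is an isomorphism from $\Aut(X)$ onto $W_{10}(2)$.
\end{proof}

\subsection{Primitivity}

\begin{proof}[Proof of Theorem \ref{primitive}]
Let $w=f^*|_V$. Since $w$ is an isometry, $w$ and $w^{-1}$ have the same spectral radius $\lambda$. We have seen that $f^*$ fixes $Q$, acts on $N$ as $\Sym^2w\oplus\mathrm{id}$, and is the identity on $T(X)$. This gives the dynamical degrees and the entropy. A Coxeter element of $W_{10}$ has spectral radius $1.17628\ldots$ \cite{McM}, and one of its positive powers lies in $W_{10}(2)$. So automorphisms of positive entropy exist.

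Assume $\lambda>1$. The nontrivial iterates of $f$ also have positive entropy, so it suffices to prove that $f$ is primitive. The numbers $\lambda^{\pm1}$ are simple eigenvalues of the Lorentzian isometry $w$, and its other eigenvalues have modulus one. The limits
$$\theta_\pm=\lim_{n\to\infty}\lambda^{-n}w^{\pm n}h$$
are nonzero nef classes with $f^*\theta_\pm=\lambda^{\pm1}\theta_\pm$, $\la\theta_\pm,\theta_\pm\ra=0$ and $\la\theta_+,\theta_-\ra>0$. The nef class $\theta=\theta_++\theta_-$ has $\theta^4=3\la\theta,\theta\ra^2>0$, so it is big. Write $\theta=A+R$ with $A$ an ample real class and $R$ an effective real divisor. Replacing the factors $\theta$ by $A$ one at a time, we find
\begin{equation}\label{positive}
\theta^d\cdot G\geq A^d\cdot G>0
\end{equation}
for every irreducible subvariety $G$ of dimension $d$ not contained in the support of $R$. On the other hand, if the class of a $d$-dimensional cycle $G$ is fixed by an iterate of $f$, then comparing eigenvalues gives
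\begin{equation}\label{vanish}
\theta_+^i\cdot\theta_-^{d-i}\cdot G=0\qquad\text{unless }d=2i.
\end{equation}

Suppose that $\pi:X\dashrightarrow B$ is dominant, $\pi\circ f=g\circ\pi$ with $g$ birational, and $d=4-\dim B\in\{1,2,3\}$. For general $b\in B$, let $G_b\subset X$ be the closure of the fiber over $b$. Over a dense open subset of $B$ the $G_b$ form a flat family, and $f(G_b)=G_{g(b)}$. So their common class $[G]$ is fixed by $f$. If $d$ is odd, \eqref{vanish} gives $\theta^d\cdot G=0$, which contradicts \eqref{positive}. Hence $d=2$ and $B$ is a surface.

The map $b\mapsto G_b$ is generically injective from $B$ to the Hilbert scheme of $X$. The closure of its image is invariant under the automorphism of the Hilbert scheme induced by $f$. Replacing $B$ by this closure, we may assume that $B$ is projective and that $g$ is an automorphism. The indeterminacy set $I$ of $\pi$ is then $f$-invariant, and $\dim I\leq2$.

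Let $M_1,M_2$ be the pull-backs by $\pi$ of two general hyperplane sections of $B$, and let $M$ be their class. They have no common component. Outside $I$, they intersect transversally along finitely many general fibers. Every component of $M_1\cap M_2$ which is contained in $I$ has dimension two, so it is an irreducible component of $I$ and is periodic under $f$. Therefore the class $M^2$ is fixed by an iterate of $f$.

Write $M=\alpha+tQ$ with $\alpha\in V$. By \eqref{vanish} and Lemma \ref{cohom}(i),
$$0=M^2\cdot\theta_\pm^2=2\la\alpha,\theta_\pm\ra^2.$$
Hence $\la\alpha,\theta\ra=0$, and so $M\cdot\theta^3=3\la\theta,\theta\ra\la\alpha,\theta\ra=0$. But $M_1$ is a general member of a nonzero linear system without fixed components, so $M\cdot\theta^3>0$ by \eqref{positive}. This contradiction shows that $f$ is primitive.
\end{proof}

Together with the earlier obstructions, this shows that the examples are minimal in two respects.

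\begin{cor}
The least $k\geq3$ for which an iterated smooth blow-up of $\PP^k$ has an automorphism of positive entropy with no imprimitive nontrivial iterate is $k=4$. For $k=4$, the least possible bound on the dimension of the centers is $r=2$.
\end{cor}

\begin{proof}
The case $k=3$ is excluded by \cite{Les}. If $k=4$ and the centers are points and curves, then by \cite{LL} an iterate of every automorphism descends to $\PP^4$, so the entropy is zero. Theorems \ref{main} and \ref{primitive} give examples with $k=4$ and $r=2$.
\end{proof}

The construction is specific to dimension four. We do not know whether such automorphisms exist on smooth blow-ups of $\PP^k$ for $k\geq5$.

\end{document}
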